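\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}

\title[NON-PERSISTENCE OF LIMIT CYCLES]
{NON-PERSISTENCE OF LIMIT CYCLES OF POLYNOMIAL VECTOR FIELDS IN $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a limit cycle born in a Hopf bifurcation of a real polynomial vector field of degree at most $n$, $n\geq 2$. When the coefficients become complex, $\Gamma$ can be continued analytically. We show that the vector fields at which the continuation breaks down fill an open set. Hence there is no set of real codimension two, in the space of coefficients, outside of which $\Gamma$ persists. This disproves the persistence assertion of Petrovskii and Landis, already for quadratic vector fields.
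\end{abstract}

\maketitle

\section{Introduction}

Let $v$ be a polynomial vector field in $\C^2$. Its complex orbits are the leaves of a singular holomorphic foliation of $\PP^2$. We ask what happens to the global objects attached to this foliation when the coefficients of $v$ move. For the harmonic current the answer is as good as possible. We show that it is very different for limit cycles, which are the link between the subject and vector fields in $\R^2$.

\medskip

We begin with some notation. Let $\mathcal A_n$ be the space of vector fields of degree at most $n$ in $\C^2$. Let $\mathcal B_n$ be the space of sums $v+g\cdot(x\partial_x+y\partial_y)$, with $v\in\mathcal A_n$ and $g$ a homogeneous polynomial of degree $n$. It parametrizes the foliations of $\PP^2$ of degree $n$. For $n\geq2$, Lins Neto and Soares \cite{LNS} found a dense open set $\mathcal H(n)\subset\mathcal B_n$ of foliations with hyperbolic singularities and no algebraic leaf. The following is due to Forn\ae ss and Sibony \cite{FS}.

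\begin{theorem}\label{FSthm}
A foliation in $\mathcal H(n)$ directs exactly one positive harmonic current of mass one, and this current depends continuously on the foliation.
\end{theorem}

Let $\Lambda$ be a finite dimensional complex affine space of polynomial vector fields.

\begin{definition}
A \emph{cycle} of $v\in\Lambda$ is a loop $\Gamma$ in a leaf of $v$. Its \emph{multiplier} $\mu(\Gamma)$ is the derivative of its holonomy. Its \emph{period} $T(\Gamma)$ is the integral over $\Gamma$ of the complex time. It is a \emph{limit cycle} if $\mu(\Gamma)\neq1$.

A \emph{continuation} of $\Gamma$ along a path $(v_s)$ in $\Lambda$ starting at $v$ is a continuous family of cycles $\Gamma_s$ of $v_s$ starting at $\Gamma$. A limit cycle is \emph{destroyed} along $(v_s)_{0\leq s\leq1}$ if it has a continuation by limit cycles for $s<1$, but no continuation for $0\le s\leq1$. We then say that $v_1$ is a \emph{singular value} for $\Gamma$.
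\end{definition}

Petrovskii and Landis \cite{PL} announced that a real quadratic vector field has at most three limit cycles. Their plan was to continue the cycles through complex coefficients until the equation is almost integrable, and to count them there. They asserted that a cycle can be continued along every path which avoids an exceptional set of real codimension two. The proof was withdrawn and the bound is false, but the question of persistence remained. It is discussed by Il'yashenko in \cite{Il02,Il06,Il08}.

\begin{definition}
A set $E\subset\Lambda$ is \emph{thin} if $B\setminus E$ is nonempty and path connected for every nonempty connected open set $B\subset\Lambda$.
\end{definition}

A countable union of real submanifolds of codimension at least two is thin. In particular, so is a countable union of complex hypersurfaces.

\medskip

The simplest limit cycles are those \emph{born in a Hopf bifurcation}. One starts from a real vector field with a singular point whose eigenvalues are imaginary and nonzero. One then takes a real limit cycle of a nearby real vector field, sufficiently close to that point. We prove that these cycles never persist.

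\begin{theorem}\label{main} (MAIN THEOREM)
Let $n\geq2$ and $\Lambda=\mathcal A_n$ or $\mathcal B_n$. Let $\Gamma$ be a limit cycle born in a Hopf bifurcation in $\Lambda$. Then the singular values for $\Gamma$ contain a nonempty open subset of $\Lambda$. For every thin set $E\subset\Lambda$, the cycle $\Gamma$ is destroyed along some path which avoids $E$, except possibly at its origin.
\end{theorem}

The phenomenon is already present in the quadratic family
$$
v_{a,\beta,\gamma}:\qquad \dot x=x^2-1+y,\qquad \dot y=(2ax+\beta)y+\gamma .
$$
For $a<0$, the field $v_{a,0,0}$ has a real center at $(0,1)$.

\begin{theorem}\label{local}
Let $\Lambda$ contain all the $v_{a,\beta,\gamma}$. Let $a_*<0$, let $\Gamma_*$ be a small real oval around the center of $v_{a_*,0,0}$, and let $O$ be any neighborhood of $v_{a_*,0,0}$ in $\Lambda$. Let $\Gamma$ be a limit cycle of $v\in\Lambda$, with $(v,\Gamma)$ close enough to $(v_{a_*,0,0},\Gamma_*)$. Then the conclusions of Theorem \ref{main} hold for $\Gamma$, with paths contained in $O$. There are real limit cycles of this kind, with $a,\beta,\gamma$ real.
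\end{theorem}

The obstruction is not a collision with a singular point or with the line at infinity. The cycle becomes infinitely long inside a compact part of the regular set, and its period tends to infinity.

\medskip

The closest earlier work is that of Calsamiglia, Deroin, Frankel and Guillot \cite{CDFG}. They fix a foliation and continue a holonomy map between two algebraic curves. They show that contraction in the holonomy pseudogroup can produce a Cantor set, and even an open set, of singularities. We borrow this idea. For a cycle the foliation itself has to move, the path has to remain closed, and the configuration has to be reached from a real periodic orbit. Il'yashenko \cite{Il06} deduced persistence from a strong form of simultaneous uniformization of the leaves. Glutsyuk \cite{G} showed that simultaneous uniformization can fail for algebraic foliations. Our covering argument is a version of the blenders of Bonatti and D\'{\i}az \cite{BD}. The power series with coefficients $\pm1$ which appear below were studied by Bousch \cite{Bo}.

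\medskip

The paths which destroy the cycle are special. We do not decide the weaker forms of the persistence problem, which ask for continuation along almost every segment, or along a small perturbation of any given path. Nor do we obtain a bound on the number of limit cycles.

\section{Proof of the Main Theorem}

From now on $\Lambda$ contains all the $v_{a,\beta,\gamma}$.

Consider a pair $(v,\Gamma)$, where $\Gamma$ is a cycle of $v$. Take a transversal through a point of $\Gamma$, with coordinate $w$, and let $P(w,v')$ be the return map for $v'$ near $v$. Up to small homotopies in the leaves, the nearby pairs correspond to the solutions of $P(w,v')=w$.

We call the pair \emph{regular} if the differential of $P(w,v')-w$, in all the variables $(w,v')$, does not vanish. The nearby pairs then form a complex manifold of the same dimension as $\Lambda$, which we call a \emph{chart}. The functions $\mu$ and $T$ are holomorphic on a chart. Where $\mu\neq1$, the projection to $\Lambda$ is a local biholomorphism.

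A path of regular pairs is covered by a chain of connected overlapping charts. If $\mu\neq1$ at one point of the path, then $\mu\not\equiv1$ on each of these charts, by the identity theorem.

\begin{lemma}\label{paths}
Let $O\subset\Lambda$ be open. Let $(v_s,\Gamma_s)$, $0\leq s<1$, be a path of regular pairs with $v_s\in O$, such that $\Gamma_0$ is a limit cycle. Suppose that $v_s\to v_1\in O$ and $|T(\Gamma_s)|\to\infty$ as $s\to1$. Let $E$ be a thin set, possibly empty, with $v_1\notin E$. Then $\Gamma_0$ is destroyed along a path in $O$ which ends at $v_1$ and avoids $E$ except possibly at $v_0$.
\end{lemma}

\begin{proof}
Cover the path by a chain of connected charts over $O$, whose projections shrink to $v_1$, and on each of which $T$ varies by at most $1$. From each chart remove the proper analytic set $\{\mu=1\}$, and then the preimage of $E$. What is left is dense and path connected. So we can replace the given path by one which avoids both sets for $s>0$. We keep the notation $(v_s,\Gamma_s)$. We still have $v_s\to v_1$ and $|T(\Gamma_s)|\to\infty$.

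Suppose that $(\Gamma_s')_{0\leq s\leq1}$ is a continuation of $\Gamma_0$ along the new path. A limit cycle of $v$ defines germs at $v$ of holomorphic functions $\mu,T$ on $\Lambda$. Consider the set of $s<1$ such that, at all times up to $s$, the cycle $\Gamma'$ is a limit cycle and defines the same germs as $\Gamma$. This set is open. It is also closed: at a limit point $\mu(\Gamma_s')=\mu(\Gamma_s)\neq1$, and the identity theorem applies. Hence $T(\Gamma_s')=T(\Gamma_s)$ for all $s<1$. This is absurd, since $T(\Gamma_s')$ is continuous on $[0,1]$.
\end{proof}

Next we describe the small cycles. Suppose that $v$ has a singular point with eigenvalues $\omega(\nu\pm i)$, where $\omega\in\C^*$ and $\nu\in\C$ is small. In a suitable affine frame,
$$
v/\omega=(\nu x-y)\partial_x+(x+\nu y)\partial_y+\text{higher order terms}.
$$
Put $x=r\cos\vartheta$, $y=r\sin\vartheta$, with $\vartheta$ real and $r$ complex. The leaves satisfy $dr/d\vartheta=\nu r+O(r^2)$, so the return map from $\vartheta=0$ to $\vartheta=2\pi$ is
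\begin{equation}\label{polar}
P(r)=r\big(e^{2\pi\nu}+O(r)\big).
\end{equation}
We call \emph{small cycles} the ones given by fixed points $r\neq0$ near $0$.

For $a\neq0,1$, put $X=1-x^2+y/(a-1)$. The field $v_{a,0,0}$ satisfies $\dot X=2xX$ and $\dot y=2axy$. So it has the multivalued first integral
$$
H=yX^{-a},
$$
which has a Morse critical point at $(0,1)$. Its small cycles are the vanishing cycles of $H$.

\begin{lemma}\label{small}
The small cycles of $v_{a,0,0}$ satisfy $\partial_\beta P\neq0$, so they give regular pairs. If $\Lambda=\mathcal A_n$ or $\mathcal B_n$, every cycle born in a Hopf bifurcation is joined to a small oval of $v_{-1,0,0}$ by a path of regular pairs.
\end{lemma}

\begin{proof}
The singular point of $v_{a,\beta,0}$ near $(0,1)$ has trace $-\beta/a$. So $\partial_\beta\nu\neq0$ at $\beta=0$, and the first assertion follows from (\ref{polar}).

The spaces $\mathcal A_n$ and $\mathcal B_n$ are invariant under affine changes of coordinates. In these spaces the frame, the number $\omega$ and the higher order terms range over a connected set, and $\nu$ is a free parameter. Join the data of the two singular points by a path in this connected set. By (\ref{polar}), for each small $r\neq0$ there is exactly one small $\nu$ for which $P(r)=r$. The resulting pairs are regular and vary continuously with $r$ and along the path.
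\end{proof}

The main technical result is the following.

\begin{theorem}\label{tech}
Let $a_*$, $\Gamma_*$ and $O$ be as in Theorem \ref{local}. There is a nonempty open set $U\subset O$ with the following property. For every $v_\infty\in U$ there is a path of regular pairs over $O$, starting at $(v_{a_*,0,0},\Gamma_*)$, along which the vector field tends to $v_\infty$, while $|T|\to\infty$ and $|\mu|\to\infty$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{local}]
In both theorems, the pair formed by $\Gamma$ and its vector field is joined to $(v_{a_*,0,0},\Gamma_*)$ by regular pairs. For Theorem \ref{main} this is Lemma \ref{small}, with $a_*=-1$ and $O=\Lambda$. Follow this path by the one in Theorem \ref{tech}, and apply Lemma \ref{paths}. With $E$ empty, we see that every point of $U$ is a singular value. For a general thin set $E$, take $v_\infty\in U\setminus E$.

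To find real limit cycles, let $\Lambda$ be the family $v_{a,\beta,\gamma}$ itself. By Theorem \ref{tech}, $\mu\not\equiv1$ on a chart at $(v_{a_*,0,0},\Gamma_*)$. The real pairs form a totally real submanifold of maximal dimension in this chart. So $\mu\neq1$ at some of them, arbitrarily close to the given pair.
\end{proof}

The rest of the paper proves Theorem \ref{tech}. Here is the strategy. We push one point of the oval, its tip, along the line $x=0$. The cycle is then dragged into two long legs, which wind along the invariant line $y=0$ in the direction of contraction. The tip has two possible moves at each step, and an infinite sequence of moves gives each leg a limit point. After a perturbation which breaks the line $y=0$, the two limit points coincide only for special parameters. We show that, as the sequence varies, these parameters fill an open set.

By Lemma \ref{small} we may move $a_*$ slightly. So we assume that $a_*$ is irrational.

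\section{Long cycles of the integrable vector fields}

In this section $\beta=\gamma=0$ and $\operatorname{Im}a<0$. We use $(x,X)$ as coordinates. The leaf $H=t$ has the equation
\begin{equation}\label{leaf}
x^2=(1-X)\Big(1-\frac{t}{h(X)}\Big),\qquad h(X)=(a-1)(X-1)X^{-a}.
\end{equation}
The function $h$ has a single critical point $X_c=a/(a-1)$, which corresponds to the singular point $(0,1)$. The other singular points in $\C^2$ lie on $X=0$. We start from the branch of $X^{-a}$ which equals $1$ at $X=1$.

\begin{lemma}\label{loops}
There are loops $\sigma,\sigma_1,\tau$ in $\C\setminus\{0,1\}$, based at $X_c$ and otherwise simple and disjoint, which turn counterclockwise around $0$, around $1$, and around both points, respectively. They have the following properties.

(i) $\tau$ is homotopic to $\sigma\sigma_1$ or to $\sigma_1\sigma$.

(ii) $|h|$ is strictly decreasing along $\sigma$ and along $\tau$.

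(iii) $\sigma_1$ bounds a disc $D_1$ containing $1$, which $h$ maps biholomorphically onto the disc $\{|t|<|h(X_c)|\}$. The loops $\sigma,\tau$ do not enter $D_1$.
\end{lemma}

\begin{proof}
The form $dh/h$ has simple poles at $0,1,\infty$, with residues $-a$, $1$, $a-1$. Since $a$ is not real, there is a nondegenerate triangle in $\C$ whose sides, read clockwise, are the vectors $-2\pi ia$, $2\pi i$, $2\pi i(a-1)$ in some order. Attach a half-infinite flat cylinder along each side. We get a sphere with three punctures, on which the three vertices become one point. The differential of the flat coordinate has simple poles at the punctures, with the above residues. So we can identify this sphere with $\PP^1$, and the differential with $dh/h$. The vertex is then $X_c$.

Take for $\sigma,\sigma_1,\tau$ the three sides, suitably oriented, and for $D_1$ the cylinder at $1$ with its puncture filled in. Then (i) and (iii) are clear. Along $\sigma$ and $\tau$ the function $\log h$ is linear, and its real part changes by $2\pi\operatorname{Im}a<0$. This gives (ii).
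\end{proof}

Near $X_c$ write $\log h=\text{const}+\xi^2$. The region $\operatorname{Re}\xi^2<0$ consists of two sectors. One of them is $D_1$, so $\sigma$ and $\tau$ both leave $X_c$ in the other. They come back to $X_c$ in the region $\operatorname{Re}\xi^2>0$. Any incoming ray can be joined to any outgoing ray by a short arc which avoids $X_c$ and along which $\operatorname{Re}\xi^2$ decreases. Fix such an arc for each of the four pairs of rays.

An infinite word in the letters $\sigma,\tau$ thus defines a path $c:[0,\infty)\to\C\setminus\{0,1\}$. It starts at $X_c$, follows the $j$-th letter on $[j-1,j]$, and uses the short arcs near integer times. It never returns to $X_c$, and the continuation $t(s)$ of $h$ along $c$ has strictly decreasing modulus.

\medskip

Fix $s>0$ and consider the leaf $H=t(s)$. By (\ref{leaf}), $x^2$ does not vanish over $c(s')$ for $s'<s$, and vanishes over $c(s)$. So $c|_{[0,s]}$ has two lifts to the leaf. They are exchanged by $x\mapsto-x$ and have a common end on the line $x=0$. We call this point the \emph{tip}. The line $x=0$ is transverse to the foliation there, because $c(s)\neq X_c$.

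By Lemma \ref{loops}(iii), the part of the leaf over $D_1$ is a double cover of a disc branched at one point. So it is a disc, and it meets $x=0$ at one point, the \emph{foot}. Join the initial points of the two lifts to the foot inside this disc. We obtain two paths from the tip to the foot, the \emph{legs}. Together they form a cycle $\Gamma_s$, which depends continuously on $s$. For $s$ near $0$ it is the vanishing cycle.

\medskip

Far from the tip, the legs are close to the invariant line $y=0$. This line is the double cover $X=1-x^2$ of the $X$-plane, branched at the origin. Let $\lambda_\pm$ be the counterclockwise lassos in this line, based at the origin, which go around $x=\pm1$ along the real axis. Let $\ell$ be the radius of $D_1$ from $1$ to $X_c$.

Any two simple arcs from $1$ to $0$ in $\C$ are isotopic. So the two lifts of $\ell\sigma\ell^{-1}$ are homotopic to $\lambda_+$ and $\lambda_-$. The loop $\sigma_1$ only changes the sheet. By Lemma \ref{loops}(i), the first $k$ letters of the word, conjugated by $\ell$, therefore lift to
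$$
\lambda_{e_1}\cdots\lambda_{e_k}\qquad\text{and}\qquad\lambda_{-e_1}\cdots\lambda_{-e_k},
$$
where $e_j=\pm1$ and the sign changes at each letter $\tau$. After labelling the legs suitably, \emph{every sequence of signs $e=(e_j)$ comes from an infinite word.}

\section{An affine model}

For $m\in\C^*$, let $A_\pm(z)=mz\pm1$. For a finite word $b=(b_1,\dots,b_l)$ of signs, put $A_b=A_{b_1}\circ\dots\circ A_{b_l}$. We will use the same notation for compositions of other maps. For $|m|<1$ and an infinite sequence of signs $e$, put
$$
S(e,m)=\sum_{j\geq1}e_jm^{j-1}=\lim_{k\to\infty}A_{(e_1,\dots,e_k)}(0).
$$

\begin{lemma}\label{blocks}
There are four words of signs, which we call blocks, each with more signs $+$ than signs $-$, such that the following holds for all $m$ near $m_*=e^{-2\pi ia_*}$.

(i) For every block $b$ and $|z|\leq2$, we have $|A_b^{-1}(z)|<3$ and $|(A_b^{-1})'(z)|<3/2$.

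(ii) For every $z$ with $|z|\leq1$, there is a block $b$ with $|A_b^{-1}(z)|<0.8$.

Moreover, there are $m_0$ arbitrarily close to $m_*$, with $|m_0|<1$, and a sequence $e^0$, such that $m_0$ is a simple zero of $S(e^0,\cdot)$.
\end{lemma}

\begin{proof}
For $m=m_*$, the maps $A_\pm$ are irrational rotations with different centers. The closure of the semigroup they generate contains all rotations about these two centers, hence all translations. So there are four words whose maps are as close as we wish to the translations by $\pm1/2$ and $\pm i/2$. By appending a high power of $A_+$ which is close to the identity, we arrange that the signs $+$ are in the majority. Then (i) holds. If $|z|\leq1$, one of the four vectors $u$ satisfies
$$
|z-u|^2\leq|z|^2-|z|/\sqrt2+1/4<0.55 .
$$
This gives (ii). Both properties persist for $m$ near $m_*$.

Take such a value $m_1$ with $|m_1|<1$. Applying (ii) repeatedly, starting from $z=0$, we get a sequence $e$ with $S(e,m_1)=0$. The function $S=S(e,\cdot)$ is not identically zero. Let $p$ be the order of its zero at $m_1$. Change the sign $e_k$, for a large $k$. The new series is $S(m)-2e_km^{k-1}$. By Rouch\'e's theorem it has a zero $m_0\neq m_1$ which tends to $m_1$ as $k\to\infty$. Since $|m_0-m_1|^p$ is comparable to $|m_0|^{k-1}$, the convergence is exponential. If this zero were multiple, we would have $S'(m_0)/S(m_0)=(k-1)/m_0$. This is impossible for large $k$, since the left side is asymptotic to $p/(m_0-m_1)$.
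\end{proof}

We fix the blocks, and a number $\kappa>0$ such that the sum of the signs in each block is at least $\kappa$ times its length. We then fix $m_0$ and $e^0$, and $a_0$ close to $a_*$ with $e^{-2\pi ia_0}=m_0$. Thus $\operatorname{Re}a_0<0$ and $\operatorname{Im}a_0<0$. We take $a_0$ so close to $a_*$ that $v_{a,0,0}\in O$ for all $a$ on the segment between them. From now on $m=e^{-2\pi ia}$.

\section{The perturbed cycles}

Let $v_0=v_{a_0,0,0}$. We write the elements of $\Lambda$ as $v=v_{a,\beta,\gamma}+\zeta$, where $\zeta$ lies in a fixed linear complement.

The line $x=0$, with coordinate $y$, is a transversal at the origin. Let $F_\pm$ be the holonomy of $v$, on this transversal, along the reversed lassos $\lambda_\pm^{-1}$. If $\gamma=0$ and $\zeta=0$, the line $y=0$ is invariant. The residues of $(2ax+\beta)/(x^2-1)$ at $\pm1$ are $a\pm\beta/2$, so in this case
\begin{equation}\label{mult}
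F_\pm(0)=0,\qquad F_\pm'(0)=m\,e^{\mp\pi i\beta}.
\end{equation}
For $v_0$, the time spent along $\lambda_\pm^{-1}$ is $\int dx/(x^2-1)=\mp\pi i$.

So we can choose a disc $\Delta=\{|y|<\rho\}$, a number $q<1$ and a neighborhood $O_0\subset O$ of $v_0$ with the following properties. For $v\in O_0$, the maps $F_\pm$ are injective near $\overline\Delta$, send $\overline\Delta$ into $\Delta$, and satisfy $|F_\pm'|\leq q$. The time spent along the leafwise path from a point of $\Delta$ to its image by $F_\pm$ differs from $\mp\pi i$ by at most $\kappa$.

\medskip

Fix a sequence of signs $e$, and consider the corresponding cycles $\Gamma_s$ of $v_0$. Let $N$ be a large integer. For $s\geq N+1$ put $k=\lfloor s\rfloor-N$. Each leg of $\Gamma_s$ is homotopic, in its leaf, to a path in two parts. The first part goes from the tip back to the point over $c(k)$, and then along $\ell$ to the line $x=0$. It ends at a nonzero point of size comparable to $|m_0|^N$, which is in $\Delta$ if $N$ is large. The second part follows $k$ reversed lassos.

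The first parts form a compact family of leafwise paths. Indeed, they depend only on $s-k$, on boundedly many letters, and on the sheet. After shrinking $O_0$, we can therefore lift them all to the leaves of any $v\in O_0$, starting from the same tip. Let $\psi_\pm(s,v)\in\Delta$ be the ends of these lifts. We may assume that $\psi_\pm$ stay close to their nonzero values at $v_0$. The perturbed legs end at
$$
\varphi_\pm(s,v)=F_{\pm e_1}\circ\dots\circ F_{\pm e_k}\big(\psi_\pm(s,v)\big).
$$
At integer values of $s$, the decompositions with $k$ and with $k-1$ are related by a homotopy which also belongs to a compact family. So $\varphi_\pm$ are continuous in $s$ and holomorphic in $v$, and the legs vary continuously up to homotopy in the leaves. The neighborhood $O_0$ does not depend on $s$ or on $e$. Put
$$
\Psi(s,v)=\varphi_+(s,v)-\varphi_-(s,v).
$$

When $\Psi(s,v)=0$, the two legs form a cycle $\Gamma(s,v)$ of $v$. If we let the tip move in the line $x=0$, then $\varphi_\pm$ become local biholomorphisms, and the return map of this cycle is $\varphi_-^{-1}\circ\varphi_+$. Hence the pair is regular as soon as some partial derivative of $\Psi$ with respect to $v$ is nonzero.

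\begin{lemma}\label{legs}
There is a constant $C$, independent of $s$ and $e$, such that the following holds for $v$ near $v_0$.

(i) If $\beta=\gamma=0$ and $\zeta=0$, then $\Psi=0$. If moreover $|e_1+\dots+e_k|>C$, then $\partial_\beta\Psi\neq0$.

(ii) If $\Psi(s,v)=0$, then $|T(\Gamma(s,v))|\geq2\pi|e_1+\dots+e_k|-2\kappa k-C$.
\end{lemma}

\begin{proof}
The foliation of $v_{a,0,0}$ is invariant under $x\mapsto-x$. This symmetry exchanges the legs and fixes the line $x=0$ pointwise, so $\Psi=0$.

Now let $\gamma=0$ and $\zeta=0$. By (\ref{mult}), $F_\pm(y)=m\,e^{\mp\pi i\beta}y\,e^{O(y)}$, and the orbits in $\Delta$ tend to $0$ geometrically. Therefore
$$
\log(\varphi_+/\varphi_-)=-2\pi i\beta(e_1+\dots+e_k)+O(1).
$$
The last term is holomorphic in $(a,\beta)$ and bounded uniformly in $s$ and $e$. By Cauchy's inequality its derivative in $\beta$ is bounded too. This proves (i).

The period is the difference of the times spent along the two legs. The first parts contribute a bounded amount. The $j$-th lassos contribute $-2\pi ie_j$, with an error of at most $2\kappa$. This proves (ii).
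\end{proof}

We shrink $O_0$ so that the lemma holds on it. Define
$$
W_k(e,v)=F_{(e_1,\dots,e_k)}(0)-F_{(-e_1,\dots,-e_k)}(0),\qquad W(e,v)=\lim_{k\to\infty}W_k(e,v).
$$
These are bounded holomorphic functions of $v\in O_0$. Since the $F_\pm$ are contractions,
\begin{equation}\label{conv}
|W_k(e,v)-W(e,v)|\leq4\rho q^k,\qquad|\Psi(s,v)-W(e,v)|\leq4\rho q^k .
\end{equation}
When $\zeta=0$, the functions $W_k$ and $W$ vanish for $\gamma=0$. So $W_k/\gamma$ and $W/\gamma$ are holomorphic in $(a,\beta,\gamma)$. Put
$$
I(a)=\int_0^1(1-u^2)^{-a-1}du=\frac{\Gamma(1/2)\,\Gamma(-a)}{2\,\Gamma(1/2-a)},
$$
where $\Gamma$ denotes Euler's function in this formula only. It does not vanish for $\operatorname{Re}a<0$.

\begin{lemma}\label{rescale}
Let $\zeta=0$, and use the coordinate $z$ defined by $y=\gamma(1-m)I(a)\,z$. As $\gamma\to0$, the maps $F_\pm$ converge, uniformly on compact sets, to affine maps with slopes $m\,e^{\mp\pi i\beta}$. The limits depend continuously on $(a,\beta)$ and are equal to $A_\pm$ for $\beta=0$. In particular, at $\beta=\gamma=0$,
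$$
W(e,\cdot)/\gamma=2(1-m)I(a)\,S(e,m).
$$
\end{lemma}

\begin{proof}
The convergence and the slopes follow from (\ref{mult}) and Taylor's formula in $(y,\gamma)$. For $\beta=0$, the function $Y=y/\gamma$ satisfies in the limit the linear equation
$$
\frac{dY}{dx}=\frac{2axY+1}{x^2-1}.
$$
The solution $Y=(1-x^2)^a\int_x^1(1-u^2)^{-a-1}du$ is holomorphic at $x=1$. So its value $I(a)$ at $x=0$ is the fixed point of the limit of $F_+$. The equation is invariant under $(x,Y)\mapsto(-x,-Y)$, so $-I(a)$ is the fixed point of the limit of $F_-$. The limits are thus $Y\mapsto mY\pm(1-m)I(a)$, which are the maps $A_\pm$ in the coordinate $z$.

For the last assertion, differentiate $W_k$ with respect to $\gamma$ at $\gamma=0$, and let $k\to\infty$.
\end{proof}

The function $g(a)=2(1-m)I(a)S(e^0,m)$ has a simple zero at $a_0$. Choose a small closed disc $\mathcal D$ centered at $a_0$, containing no other zero of $g$, and on which (i) and (ii) of Lemma \ref{blocks} hold. Let $4\delta$ be the minimum of $|g|$ on $\partial\mathcal D$. We will use Rouch\'e's theorem in the following form.

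\smallskip

$(\ast)$ \emph{A holomorphic function of $a$ which differs from $g$ by at most $3\delta$ on $\mathcal D$ has exactly one zero in $\mathcal D$. This zero is simple and lies in the interior.}

\smallskip

By the maximum principle in $\gamma$, the first estimate in (\ref{conv}) remains true after division by $\gamma$, with another constant. So there are $K$ and $\varepsilon>0$ such that
\begin{equation}\label{close}
|W(e,v)/\gamma-g(a)|\leq\delta,\qquad|W_k(e,v)/\gamma-g(a)|\leq\delta,
\end{equation}
whenever $a\in\mathcal D$, $|\beta|,|\gamma|\leq\varepsilon$, $\zeta=0$, $k\geq K$, and $e$ has the same first $K$ terms as $e^0$.

\section{The open set of singular values}

We work in the coordinate $z$ of Lemma \ref{rescale}. Let $\D=\{|z|\leq R\}$, where $R\geq4$ is so large that $A_\pm$ send $\D$ into its interior for all $a\in\mathcal D$.

Choose $\beta_1$ with $\operatorname{Im}\beta_1>0$ and $|\beta_1|<\varepsilon$ small. Then the slope $m\,e^{-\pi i\beta_1}$ is larger in modulus than the slope $m\,e^{\pi i\beta_1}$. Next choose $\gamma_1\neq0$ very small. By Lemmas \ref{blocks} and \ref{rescale}, there are a ball $B$ centered at $(\beta_1,\gamma_1,0)$ and a number $\theta<1$ such that the following holds for $a\in\mathcal D$ and $(\beta,\gamma,\zeta)\in B$.

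\smallskip

(B1) $\D$ is contained in $\Delta$, and $F_\pm(\D)\subset\D$.

(B2) For each block $b$, the map $F_b^{-1}$ is defined on $\{|z|\leq2\}$, takes its values in $\D$, and has derivative at most $2$ in modulus.

(B3) For every $z$ with $|z|\leq1$, there is a block $b$ with $|F_b^{-1}(z)|\leq0.9$.

(B4) If $b$ is a block or the single sign $+$, then $\sup_\D|F_{-b}'|\leq\theta\inf_\D|F_b'|$.

\smallskip

For (B4) we used that the signs $+$ are in the majority in each block. We take $B$ so small that $\gamma\neq0$ on $B$, and that the first inequality of (\ref{close}) holds there with $2\delta$ in place of $\delta$. This is possible because the functions $W(e,\cdot)$ are uniformly bounded, hence equicontinuous.

\begin{lemma}\label{blender}
There is a nonempty open set $U$ of vector fields, with $a\in\mathcal D$ and $(\beta,\gamma,\zeta)\in B$, and a finite word $w$ which begins with the first $K$ terms of $e^0$, with the following property. For every $v\in U$ there are blocks $b_1,b_2,\dots$ such that the sequence $e=wb_1b_2\cdots$ satisfies $W(e,v)=0$.
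\end{lemma}

\begin{proof}
Let $w$ consist of the first $K$ terms of $e^0$, followed by $l$ signs $+$. Take $(\beta,\gamma,\zeta)=(\beta_1,\gamma_1,0)$. By (\ref{close}) and $(\ast)$, there is a value of $a$ inside $\mathcal D$ for which $F_w(0)=F_{-w}(0)$. By (B4),
$$
\sup_\D|F_{-w}'|\,\big/\inf_\D|F_w'|\longrightarrow0\qquad\text{as }l\to\infty,
$$
uniformly for $a\in\mathcal D$. By Koebe's theorem, $F_w(\D)$ contains the disc of radius $R|F_w'(0)|/4$ centered at $F_w(0)$. So for $l$ large, $F_{-w}(\D)$ lies in the interior of $F_w(\D)$. The map $Q_0=F_w^{-1}\circ F_{-w}$ is then defined on $\D$, and
$$
|Q_0(0)|<1,\qquad\sup_\D|Q_0'|<\frac1{20R}.
$$
These conditions remain true for all $v$ in a neighborhood $U$ of the chosen vector field in $\Lambda$.

Fix $v\in U$. Suppose that $Q_j$ is defined on $\D$, with $|Q_j(0)|\leq1$ and $|Q_j'|\leq1/(20R)$. Then $Q_j(\D)$ lies within $1/20$ of $Q_j(0)$. By (B3), choose a block $b=b_{j+1}$ with $|F_b^{-1}(Q_j(0))|\leq0.9$, and put
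$$
Q_{j+1}=F_b^{-1}\circ Q_j\circ F_{-b}.
$$
By (B1) and (B2), this map is defined on $\D$ and $|Q_{j+1}(0)|\leq0.9+2/20=1$. By (B4), $|Q_{j+1}'|\leq1/(20R)$. So the construction goes on forever, and for every $j$
$$
F_w\circ F_{b_1}\circ\dots\circ F_{b_j}\big(Q_j(0)\big)=F_{-w}\circ F_{-b_1}\circ\dots\circ F_{-b_j}(0).
$$
Letting $j\to\infty$ gives $W(e,v)=0$.
\end{proof}

\section{Proof of Theorem \ref{tech}}

Let $v_\infty\in U$ have coordinates $(a_\infty,\beta_\infty,\gamma_\infty,\zeta_\infty)$, and let $e$ be given by Lemma \ref{blender}. By the choice of $\kappa$,
\begin{equation}\label{drift}
e_1+\dots+e_k\geq\kappa k-O(1).
\end{equation}
We use the cycles and the function $\Psi$ attached to this sequence.

Let $\mathcal P$ be the following path in the variables $(\beta,\gamma,\zeta)$. It goes straight from $(0,0,0)$ to $(0,\gamma_1,0)$, then straight to $(\beta_1,\gamma_1,0)$, and then inside $B$ to $(\beta_\infty,\gamma_\infty,\zeta_\infty)$.

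On the first segment, $\Psi/\gamma$ is holomorphic in $(a,\gamma)$, by Lemma \ref{legs}(i). It converges uniformly to $W/\gamma$ as $s\to\infty$, by (\ref{conv}) and the maximum principle in $\gamma$. On the rest of $\mathcal P$, the coordinate $\gamma$ stays away from $0$, and the same convergence follows directly from (\ref{conv}). Hence there is $s_1$ such that
$$
|\Psi(s,v)/\gamma-g(a)|\leq3\delta
\qquad\text{for }s\geq s_1,\ a\in\mathcal D,\ (\beta,\gamma,\zeta)\in\mathcal P .
$$
By $(\ast)$, the equation $\Psi/\gamma=0$ has exactly one solution $a=a(s;\beta,\gamma,\zeta)$ in $\mathcal D$. It is simple and depends continuously on the data. By (\ref{drift}), we can also take $s_1$ so large that Lemma \ref{legs}(i) gives $\partial_\beta\Psi\neq0$ at $s=s_1$, for all the fields $v_{a,0,0}$ with $a\in\mathcal D$.

We now build the path of regular pairs in three stages.

\medskip

Stage 1: \emph{the integrable fields.} Keep $\beta=\gamma=0$ and $\zeta=0$. Move $a$ from $a_*$ to $a_0$, following the vanishing cycle. Then follow the cycles $\Gamma_s$ of $v_0$ up to $s=s_1$. Then move $a$ from $a_0$ to $a(s_1;0,0,0)$, following $\Gamma(s_1,v_{a,0,0})$.

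All these cycles have trivial holonomy, and they belong to a family with two complex parameters, $a$ and the leaf. On this family $\partial_\beta P$ is holomorphic in local coordinates. It is nonzero at the beginning of the path, by Lemma \ref{small}, and at the end, by the choice of $s_1$. So its zero set is a proper analytic subset. We avoid it by a small deformation of the path with fixed ends. All the pairs are then regular.

\medskip

Stage 2: \emph{breaking the invariant line.} Keep $s=s_1$. Move $(\beta,\gamma,\zeta)$ along $\mathcal P$, with $a=a(s_1;\beta,\gamma,\zeta)$. Then $\Psi=0$, so we get a path of cycles which begins where Stage 1 ends. Apart from the initial point we have $\gamma\neq0$, hence $\partial_a\Psi\neq0$. So the pairs are regular.

\medskip

Stage 3: \emph{pushing the tip.} Keep $(\beta,\gamma,\zeta)=(\beta_\infty,\gamma_\infty,\zeta_\infty)$, and let $s$ go from $s_1$ to infinity, with $a=a(s;\beta_\infty,\gamma_\infty,\zeta_\infty)$. Again $\Psi=0$ and $\partial_a\Psi\neq0$. By $(\ast)$ and Lemma \ref{blender}, $a_\infty$ is the only zero of $W(e,\cdot)$ in $\mathcal D$. Since $\Psi\to W$ uniformly, $a$ tends to $a_\infty$, and the vector field tends to $v_\infty$.

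By Lemma \ref{legs}(ii) and (\ref{drift}),
$$
|T|\geq(2\pi-2)\kappa k-O(1)\longrightarrow\infty .
$$

It remains to estimate the multiplier. It is the quotient of the derivatives of $\varphi_+$ and $\varphi_-$ with respect to the tip. The first parts of the legs contribute a factor which is bounded above and below. The orbits of $\psi_\pm$ and of $0$ under the successive contractions approach each other geometrically. So, up to another such factor,
$$
|\mu|\sim\frac{|F_{(e_1,\dots,e_k)}'(0)|}{|F_{(-e_1,\dots,-e_k)}'(0)|}.
$$
The orbits of $0$ stay in $\D$, by (B1). By (B4), each complete block in $(e_1,\dots,e_k)$ contributes a factor of at least $1/\theta$. The word $w$ and the last incomplete block contribute factors bounded below. Hence $|\mu|\to\infty$.

All three stages take place over $O$. This proves Theorem \ref{tech}. \qed

\section{Limit cycles and harmonic currents}

The open set of singular values contains generic foliations. So we can compare the Main Theorem with Theorem \ref{FSthm}.

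\begin{corollary}
Let $n\geq2$. There is a path $(v_s)_{0\leq s\leq1}$ in $\mathcal H(n)$ along which the harmonic current varies continuously and a limit cycle is destroyed. The possible endpoints $v_1$ contain a nonempty open set.
\end{corollary}

\begin{proof}
Apply Theorem \ref{tech} with $\Lambda=\mathcal B_n$, and take $v_1$ in the nonempty open set $U\cap\mathcal H(n)$. A final segment of the path in Stage 3 lies in $\mathcal H(n)$ and consists of limit cycles. Apply Lemma \ref{paths} with $O=\mathcal H(n)$, and then Theorem \ref{FSthm}.
\end{proof}

\begin{remark}
In Stage 3 the cycles stay in a fixed compact subset of $\C^2$ which contains no singular point. Their legs converge to two infinite leafwise paths. These paths issue from the same point of the line $x=0$, and the holonomy expands exponentially along both of them. For a periodic tail of $e$, this limit is a connection between two limit cycles. The open set $U$ appears because all the sequences of blocks can be reached from a single oval.
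\end{remark}

\begin{remark}
Allowing the cycles to cross the line at infinity does not help. An element of $\mathcal A_n$ or $\mathcal B_n$ is a section of $T\PP^2\otimes\mathcal O(n-1)$. Away from the zeros of this section, the time form is a holomorphic $1$-form on the leaves in $\PP^2$, and it depends continuously on the vector field. So the period is still continuous along any continuation, and the proof of Lemma \ref{paths} applies unchanged.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BD} C. Bonatti, L. J. D\'{\i}az, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996), 357--396.

\bibitem{Bo} T. Bousch, \emph{Connexit\'e locale et par chemins h\"olderiens pour les syst\`emes it\'er\'es de fonctions}, preprint, 1993.

\bibitem{CDFG} G. Calsamiglia, B. Deroin, S. Frankel, A. Guillot, \emph{Singular sets of holonomy maps for algebraic foliations}, J. Eur. Math. Soc. 15 (2013), 1067--1099.

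\bibitem{FS} J. E. Forn\ae ss, N. Sibony, \emph{Unique ergodicity of harmonic currents on singular foliations of $\PP^2$}, Geom. Funct. Anal. 19 (2010), 1334--1377; arXiv:math/0606744.

\bibitem{G} A. Glutsyuk, \emph{Nonuniformizable skew cylinders: a counterexample to the simultaneous uniformization problem}, C. R. Acad. Sci. Paris S\'er. I 332 (2001), 209--214.

\bibitem{Il02} Yu. Il'yashenko, \emph{Centennial history of Hilbert's 16th problem}, Bull. Amer. Math. Soc. 39 (2002), 301--354.

\bibitem{Il06} Yu. Il'yashenko, \emph{Persistence theorems and simultaneous uniformization}, Proc. Steklov Inst. Math. 254 (2006), 184--200.

\bibitem{Il08} Yu. Il'yashenko, \emph{Some open problems in real and complex dynamical systems}, Nonlinearity 21 (2008), T101--T107.

\bibitem{LNS} A. Lins Neto, M. G. Soares, \emph{Algebraic solutions of one-dimensional foliations}, J. Differential Geom. 43 (1996), 652--673.

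\bibitem{PL} I. G. Petrovskii, E. M. Landis, \emph{On the number of limit cycles of the equation $dy/dx=P(x,y)/Q(x,y)$, where $P$ and $Q$ are polynomials of the second degree}, Mat. Sbornik 37 (1955), 209--250.

\end{thebibliography}

\end{document}
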